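\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Cant}{\mathfrak{C}}
\DeclareMathOperator{\dist}{dist}

\title{The Dehn function of Thompson's group $V$ is almost quadratic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thompson's groups $F$ and $T$ have quadratic Dehn functions, by theorems of Guba
\cite{GubaF} and Migliorini \cite{Migliorini}. For $V$, Guba \cite{GubaFTV} obtained the
upper bound $n^{11}$, which Lorrain \cite{Lorrain} recently lowered to $n^6$. We give a
short proof of the sextic bound, by cutting a loop of length $n$ into $O(n^2)$ loops of
length $O(\log n)$. The same proof shows that the Dehn function of $V$ is
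$O(n^2(\log n)^{2+\varepsilon})$ for every $\varepsilon>0$.
\end{abstract}

\tableofcontents

\section{Introduction}

The Dehn function of a finitely presented group counts the relators needed to certify that
a word of given length is trivial. Thompson's groups $F<T<V$ (see \cite{CFP}) contain
$\mathbb{Z}^2$, so they are not hyperbolic and their Dehn functions are at least quadratic.
Guba found polynomial upper bounds for all three, with $n^7$ for $T$ and $n^{11}$ for $V$
\cite{GubaFTV}, and later proved that the Dehn function of $F$ is exactly quadratic
\cite{GubaF}.

For $T$, the exponent was reduced to $5$ by Wang, Zheng and Zhang \cite{WZZ}, and then to
$2$ by Migliorini \cite{Migliorini}.

For $V$, the best bound so far is Lorrain's $n^6$ \cite{Lorrain}. Its proof refines Guba's
method: it estimates the areas of the relators in an infinite presentation, using the
quadratic bounds for $F$ and $T$, and then tracks the cost of multiplying normal forms. In a
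related direction, Weis \cite{Weis} has shown that $V$ has polynomial \emph{homological}
filling functions in all degrees. Here we recover Lorrain's theorem and lower the bound to
$n^2(\log n)^{2+\varepsilon}$. We need no normal forms, no explicit relators, and none of
the results just mentioned. The conjecture that the Dehn function of $V$ is exactly
quadratic (see \cite{Migliorini}) is not settled by our argument.

Section~\ref{sec:loops} fills loops in an auxiliary graph by grids of squares.
Section~\ref{sec:merging} maps these grids back to $V$. Section~\ref{sec:bound} combines
the two steps and proves the main result, Theorem~\ref{thm:main}.

\subsection{A presentation for Thompson's group \texorpdfstring{$V$}{V}}

Let $\Cant=\{0,1\}^{\mathbb{N}}$. We label the vertices of a finite rooted binary tree, in
which every vertex has zero or two children, by binary words in the usual way. The group
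$V$ consists of the bijections $g\colon\Cant\to\Cant$ for which there are two such trees,
with leaves $a_1,\dots,a_r$ and $b_1,\dots,b_r$ listed in some order, such that
\begin{equation}\label{eq:diagram}
    g(a_i\xi)=b_i\xi\qquad(1\leq i\leq r,\ \xi\in\Cant).
\end{equation}
We then say that $g$ has a \textbf{diagram with $r$ leaves}. Maps are composed from right
to left.

Let $S$ be the set of elements that have a diagram with at most four leaves. It is finite
and closed under inverses. The one fact we quote about $V$ is that it is finitely presented,
with standard generators $x_0,x_1,c_1,\pi_0$ \cite[\S6]{CFP}. These have diagrams with
$3,4,3,3$ leaves, so $S$ generates $V$. We fix any finite presentation
$V=\langle S\mid R\rangle$, and write $\dist(g,h)$ for the word length of $g^{-1}h$ with
respect to $S$.

\subsection{Dehn functions and van Kampen diagrams}

\begin{definition}[Dehn function]
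    If the words $u$ and $v$ represent the same element of $V$, then $\|u=v\|$ is the least
    number of cells in a van Kampen diagram over $\langle S\mid R\rangle$ with boundary word
    $uv^{-1}$. The \textbf{Dehn function} is
    \begin{equation*}
        \delta(n)=\max\big\{\|w=1\| : w\text{ has length at most $n$ and represents }1\big\}.
    \end{equation*}
\end{definition}

The function $\delta$ is finite and non-decreasing. We use the standard consequence of van
Kampen's lemma that area is subadditive: if a disc is cut into regions whose boundary words
represent $1$, then the area of its boundary word is at most the sum of the areas of those
words. The Dehn function $\delta'$ of any other finite presentation of $V$ satisfies
$\delta'(n)\leq C\delta(Cn+C)+Cn+C$ for some constant $C$
\cite[Proposition 1.3.3]{Bridson}. So the bounds we prove hold for every finite
presentation.

\subsection{Charts and frames}

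It is convenient to take elements of $V$ apart into pieces that need not be surjective.

\begin{definition}[charts]
    A \textbf{chart} is an injective map $e\colon\Cant\to\Cant$ such that $e(a_i\xi)=b_i\xi$
    for all $i$ and $\xi$, where $a_1,\dots,a_r$ are the leaves of a finite binary tree and
    $b_1,\dots,b_r$ are binary words. For a binary word $a$, we write $ea$ for the chart
    $\xi\mapsto e(a\xi)$. If $e$ and $f$ are charts with disjoint images, their
    \textbf{merge} $e\vee f$ is the chart
    \begin{equation*}
        0\xi\mapsto e(\xi),\qquad 1\xi\mapsto f(\xi).
    \end{equation*}
    We also allow an \textbf{empty chart} $\varnothing$, which has empty image and satisfies
    $e\vee\varnothing=\varnothing\vee e=e$ for all $e$.
\end{definition}

The elements of $V$ are exactly the surjective charts, and every non-empty chart satisfies
$e=e0\vee e1$.

\begin{definition}[frames]
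    A \textbf{frame} is a finite set of non-empty charts whose images partition $\Cant$. To
    \textbf{split} a chart $e$ in a frame is to replace it by $e0$ and $e1$. Two frames are
    \textbf{adjacent}, and joined by an edge with \textbf{label} $e$, if one is obtained
    from the other by splitting $e$. In a \textbf{path} of frames, consecutive terms are
    adjacent or equal.
\end{definition}

The frames with one element are the sets $\{g\}$ with $g\in V$. The graph of frames is the
$1$-skeleton of the Stein--Farley complex of $V$ \cite{Brown,Stein,Farley}.

\subsection{General strategy}

A trivial word of length $n$ gives a loop of frames, which bounds a grid with $O(n^2)$
squares. The frames inside the grid can be large, and we have to merge each of them into a
single element of $V$ in such a way that adjacent frames give nearby elements. Only $O(n)$
charts occur in the whole grid. We therefore give each of them a binary name of length
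$O(\log n)$, once and for all, and let the names dictate the order of merging. Every square
then becomes a loop of length $O(\log n)$ in $V$, and induction on $n$ finishes the proof.

Several ingredients have earlier sources. The grid is an explicit form of the quadratic
isoperimetric inequality in Farley's $\mathrm{CAT}(0)$ cube complex \cite{Farley}. Young
\cite{Young} used a filling in a non-positively curved space as a template for cutting up
words in $\mathrm{SL}(n;\mathbb{Z})$, and repeated subdivision of loops is a familiar way to
bound Dehn functions \cite{Papasoglu}. Closest to our approach is \cite{Weis}, which pushes
chains down the Stein--Farley complex one level at a time, with random choices that tend to
agree at neighbouring vertices. We instead descend in a single deterministic step. Our
merging rule is the Patricia trie of Morrison \cite{Morrison}, and the proof of
Lemma~\ref{lem:extract} moves through it in the manner of Huet's zipper \cite{Huet}. Trees
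of logarithmic depth were used by Birget \cite{Birget} to estimate word length in $V$.

\section{Loops of frames}\label{sec:loops}

We first turn generators into short paths.

\begin{lemma}\label{lem:path}
    For $g\in V$ and $s\in S$, there is a path of six steps from $\{g\}$ to $\{gs\}$.
\end{lemma}
\begin{proof}
    Write $s(a_i\xi)=b_i\xi$ as in \eqref{eq:diagram}, with $r\leq4$. Then $(gs)a_i=gb_i$
    for all $i$. So the frame $\{gb_1,\dots,gb_r\}$ is reached by $r-1\leq3$ splittings both
    from $\{g\}$ and from $\{gs\}$. Repeating a frame if necessary gives exactly six steps.
\end{proof}

To contract a loop, we split the labels of its edges one after another, largest first.

\begin{lemma}[grid]\label{lem:grid}
    Let $P_0,\dots,P_m$ be a path of frames with $P_0=P_m=\{1\}$. There are an integer
    $k\leq m$ and frames $P_i^j$, for $0\leq i\leq m$ and $0\leq j\leq k$, such that:
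    \begin{enumerate}
        \item[(a)] $P_i^0=P_i$ for all $i$, and $P_0^j=P_m^j$ for all $j$;
        \item[(b)] every row ($j$ fixed) and every column ($i$ fixed) is a path, and the row
            $j=k$ is constant;
        \item[(c)] at most $3m+1$ different charts occur in these frames.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Let $\mu(e)$ be the measure of the image of a chart $e$, for the uniform measure on
    $\Cant$. It is positive for non-empty charts, so $\mu(e0)$ and $\mu(e1)$ are strictly
    smaller than $\mu(e)$. List the distinct labels of the edges of the given path as
    $f_1,\dots,f_k$, with
    \begin{equation*}
        \mu(f_1)\geq\mu(f_2)\geq\dots\geq\mu(f_k).
    \end{equation*}
    Let $\sigma_j$ be the operation that splits $f_j$ in every frame containing it and fixes
    all other frames. Put $P_i^0=P_i$ and $P_i^j=\sigma_j(P_i^{j-1})$. Then (a) holds and the
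    columns are paths.

    For the rows, consider two frames joined by an edge with label $f_l$, say
    \begin{equation*}
        Q\cup\{f_l\}\qquad\text{and}\qquad Q\cup\{f_l0,\,f_l1\}.
    \end{equation*}
    If $j<l$, then $f_j\neq f_l$ and $\mu(f_j)\geq\mu(f_l)$, so $f_j$ is none of $f_l$,
    $f_l0$, $f_l1$. Hence $\sigma_j$ can only affect $Q$, and the two resulting frames are
    again joined by an edge with label $f_l$. The operation $\sigma_l$ takes the first frame
    to the second and fixes the second. Equal frames stay equal under every $\sigma_j$. So an
    edge with label $f_l$ in row $0$ persists in the rows $j<l$, and has collapsed in the
    rows $j\geq l$. This proves (b).

    Every frame $P_i^j$ is reached from $\{1\}$ along edges with labels among
    $f_1,\dots,f_k$. So it contains only charts of the form $1$, $f_l$, $f_l0$ or $f_l1$,
    which proves (c).
\end{proof}

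\section{Merging frames}\label{sec:merging}

We now return from frames to group elements. Our only tool for estimating distances is the
following observation.

\begin{lemma}[rebracketing]\label{lem:rebracket}
    Suppose that $g,h\in V$ are both obtained by merging the same list of at most four
    charts, each used once, in any order and with any bracketing. Then $\dist(g,h)\leq1$.
\end{lemma}
\begin{proof}
    Deleting the empty charts from the two expressions does not change their values. The two
    bracketings are then binary trees whose leaves carry the remaining charts
    $e_1,\dots,e_r$, with $r\leq4$. If $e_i$ sits at the leaf $a_i$ for $h$ and at the leaf
    $b_i$ for $g$, then $h(a_i\xi)=e_i(\xi)=g(b_i\xi)$. Thus $g^{-1}h(a_i\xi)=b_i\xi$, and
    $g^{-1}h\in S$.
\end{proof}

For larger sets of charts, we choose the bracketing by means of names.

\begin{definition}[merging by names]
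    Let $Q$ be a set of non-empty charts with pairwise disjoint images. Suppose that its
    members have been given distinct \textbf{names} in $\{0,1\}^d$. We define a chart $[Q]$
    by induction on $d$. If $d=0$, then $Q$ has at most one member, and $[Q]$ is that member,
    or $\varnothing$ if there is none. If $d>0$, let $Q^0$ and $Q^1$ consist of the members
    whose names begin with $0$ and $1$, respectively. Delete the first digit of each name and
    put
    \begin{equation*}
        [Q]=[Q^0]\vee[Q^1].
    \end{equation*}
\end{definition}

For example, if $e,f,g$ are named $00,01,11$, then
$[\{e,f,g\}]=(e\vee f)\vee(\varnothing\vee g)=(e\vee f)\vee g$. By induction, the image of
$[Q]$ is the union of the images of the members of $Q$, and $[\{e\}]=e$ whatever the name of
$e$. In particular, $[P]\in V$ when $P$ is a frame.

The key point is that one chart can be pulled out of such a merge with two generators per
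digit of its name.

\begin{lemma}[extraction]\label{lem:extract}
    Let $Q\cup\{e\}$, with $e\notin Q$, be a set of non-empty charts with distinct names in
    $\{0,1\}^d$. Let $x$ be a possibly empty chart. Suppose that the images of $x$, $e$ and
    the members of $Q$ are pairwise disjoint and cover $\Cant$. Then
    \begin{equation*}
        \dist\big(x\vee[Q\cup\{e\}],\ (x\vee e)\vee[Q]\big)\leq2d.
    \end{equation*}
\end{lemma}
\begin{proof}
    We use induction on $d$. If $d=0$, then $Q$ is empty and both elements equal $x\vee e$.

    Let $d>0$. Let $A$ consist of the members of $Q$ whose names begin with the same digit as
    that of $e$, and let $B=Q\setminus A$. Form $[A]$, $[A\cup\{e\}]$ and $[B]$ with the
    first digit of each name deleted. By definition, $[Q\cup\{e\}]$ is the merge of
    $[A\cup\{e\}]$ and $[B]$ in some order, and $[Q]$ is the merge of $[A]$ and $[B]$ in some
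    order. Consider the following four elements of $V$:
    \begin{align*}
        h_1&=x\vee[Q\cup\{e\}], & h_2&=(x\vee[B])\vee[A\cup\{e\}],\\
        h_3&=\big((x\vee[B])\vee e\big)\vee[A], & h_4&=(x\vee e)\vee[Q].
    \end{align*}
    Lemma~\ref{lem:rebracket}, applied to $x$, $[B]$, $[A\cup\{e\}]$, gives
    $\dist(h_1,h_2)\leq1$. The induction hypothesis, with $x\vee[B]$ in place of $x$ and $A$
    in place of $Q$, gives $\dist(h_2,h_3)\leq2(d-1)$. Lemma~\ref{lem:rebracket}, applied to
    $x$, $[B]$, $e$, $[A]$, gives $\dist(h_3,h_4)\leq1$. Hence $\dist(h_1,h_4)\leq2d$.
\end{proof}

Three extractions are enough to compare adjacent frames.

\begin{corollary}\label{cor:adjacent}
    Let $P$ and $P'$ be adjacent frames, and suppose that the members of $P\cup P'$ have
    distinct names in $\{0,1\}^d$. Then $\dist([P],[P'])\leq6d$.
\end{corollary}
\begin{proof}
    By symmetry, we may write $P=Q\cup\{e\}$ and $P'=Q\cup\{e0,e1\}$. By
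    Lemma~\ref{lem:extract} with $x=\varnothing$, the element $[P]$ is within $2d$ of
    $e\vee[Q]$, and $[P']$ is within $2d$ of $e0\vee[Q\cup\{e1\}]$. By the same lemma with
    $x=e0$, this last element is within $2d$ of $(e0\vee e1)\vee[Q]=e\vee[Q]$.
\end{proof}

\section{Bound on the Dehn function of \texorpdfstring{$V$}{V}}\label{sec:bound}

Merging every frame in a grid bounds $\delta$ in terms of its own values at much smaller
arguments.

\begin{theorem}\label{thm:recursion}
    For every integer $n\geq1$,
    \begin{equation*}
        \delta(n)\leq37\,n^2\,\delta\big(L(n)\big),\qquad
        \text{where }L(n)=37\lceil\log_2(18n+1)\rceil.
    \end{equation*}
\end{theorem}
\begin{proof}
    The right-hand side is non-decreasing in $n$, so it suffices to bound the area of a word
    $w=s_1\cdots s_n$ of length exactly $n$ that represents $1$. Let $g_t\in V$ be
    represented by $s_1\cdots s_t$, so that $g_0=g_n=1$. Lemma~\ref{lem:path} gives a path of
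    frames $P_0,\dots,P_{6n}$ with $P_{6t}=\{g_t\}$ for all $t$. Apply Lemma~\ref{lem:grid}
    to obtain frames $P_i^j$, with $0\leq i\leq6n$ and $0\leq j\leq k\leq6n$. They contain at
    most $18n+1$ charts altogether. Give these charts distinct names in $\{0,1\}^d$, where
    $d=\lceil\log_2(18n+1)\rceil$.

    Cut the rectangle $[0,6n]\times[0,k]$ into unit squares, and place the element
    $[P_i^j]\in V$ at the vertex $(i,j)$. Label each edge, running from an element $g$ to an
    element $h$, by a shortest word representing $g^{-1}h$. By Corollary~\ref{cor:adjacent},
    these words have length at most $6d$. Since $P_0^j=P_{6n}^j$, we can use the same words
    on the left and right sides of the rectangle, so that both sides read the same word $v$.
    The top row is constant, so the top side reads the empty word. Since
    $[P_{6t}^0]=g_t$, the bottom side reads $w_1\cdots w_n$, where $w_t$ has length at most
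    $36d$ and represents the same element as $s_t$. For $n=3$ the picture is as follows.
    \begin{equation*}
        \begin{tikzpicture}
            \fill[blue!20] (4,1) rectangle (4.5,1.5);
            \draw[step=0.5, gray] (0,0) grid (9,2.5);
            \draw[thick] (0,0) rectangle (9,2.5);
            \node[left] at (0,1.25) {$v$};
            \node[right] at (9,1.25) {$v$};
            \node[above] at (4.5,2.5) {empty word};
            \foreach \a/\b/\t in {0/3/1, 3/6/2, 6/9/3} {
                \path (\a,0) -- node[below] {$w_{\t}$} (\b,0);
                \draw[thick, -stealth] (\a,0) to[bend right=55]
                    node[below] {$s_{\t}$} (\b,0);
            }
        \end{tikzpicture}
    \end{equation*}
    There are at most $36n^2$ squares. The boundary word of each represents $1$ and has
    length at most $24d$. The boundary word $w_1\cdots w_nvv^{-1}$ of the rectangle is freely
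    equal to $w_1\cdots w_n$, so
    \begin{equation*}
        \|w_1\cdots w_n=1\|\leq36n^2\,\delta(24d).
    \end{equation*}
    Moreover, $\|s_t=w_t\|\leq\delta(36d+1)$ for each $t$. Therefore
    \begin{equation*}
        \|w=1\|\leq36n^2\,\delta(24d)+n\,\delta(36d+1)\leq37n^2\,\delta(37d).\qedhere
    \end{equation*}
\end{proof}

All that is left is to solve this recursion.

\begin{theorem}\label{thm:main}
    For every $\varepsilon>0$, the Dehn function of Thompson's group $V$ satisfies
    \begin{equation*}
        \delta(n)=O\big(n^2(\log n)^{2+\varepsilon}\big).
    \end{equation*}
    In particular, $\delta(n)=O(n^6)$.
\end{theorem}
\begin{proof}
    Since $L(n)=O(\log n)$, there is an integer $n_0\geq1$ such that
    \begin{equation*}
        L(n)<n\qquad\text{and}\qquad 37L(n)^{2+\varepsilon}\leq n^{\varepsilon}
        \qquad\text{for all }n>n_0.
    \end{equation*}
    Put $K=\delta(n_0)$. We claim that $\delta(n)\leq Kn^{2+\varepsilon}$ for all $n\geq1$.
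    For $n\leq n_0$, this holds because $\delta$ is non-decreasing. For $n>n_0$,
    Theorem~\ref{thm:recursion} and the induction hypothesis for $L(n)<n$ give
    \begin{equation*}
        \delta(n)\leq37n^2\,\delta\big(L(n)\big)
        \leq37K\,n^2L(n)^{2+\varepsilon}\leq Kn^{2+\varepsilon}.
    \end{equation*}
    This proves the claim, and $\varepsilon=4$ gives the sextic bound. The intermediate
    estimate $\delta(n)\leq37Kn^2L(n)^{2+\varepsilon}$, now known for all $n>n_0$, is the
    stronger bound in the statement.
\end{proof}

\begin{thebibliography}{Mor68}

\bibitem[Bir04]{Birget}
Birget, J.-C. (2004). The groups of Richard Thompson and complexity.
\emph{Internat. J. Algebra Comput.}, 14:569--626.

\bibitem[Bri02]{Bridson}
Bridson, M. R. (2002). The geometry of the word problem. In \emph{Invitations to Geometry
and Topology}. Oxford University Press.

\bibitem[Bro87]{Brown}
Brown, K. S. (1987). Finiteness properties of groups. \emph{J. Pure Appl. Algebra},
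44:45--75.

\bibitem[CFP96]{CFP}
Cannon, J. W., Floyd, W. J., and Parry, W. R. (1996). Introductory notes on Richard
Thompson's groups. \emph{Enseign. Math.}, 42:215--256.

\bibitem[Far05]{Farley}
Farley, D. S. (2005). Actions of picture groups on CAT(0) cubical complexes.
\emph{Geom. Dedicata}, 110:221--242.

\bibitem[Gub00]{GubaFTV}
Guba, V. S. (2000). Polynomial isoperimetric inequalities for Richard Thompson's groups
$F$, $T$, and $V$. In \emph{Algorithmic Problems in Groups and Semigroups}, pages 91--120.
Birkh\"auser.

\bibitem[Gub06]{GubaF}
Guba, V. S. (2006). The Dehn function of Richard Thompson's group $F$ is quadratic.
\emph{Invent. Math.}, 163:313--342.

\bibitem[Hue97]{Huet}
Huet, G. (1997). The zipper. \emph{J. Funct. Programming}, 7:549--554.

\bibitem[Lor26]{Lorrain}
Lorrain, A. (2026). The Dehn function of Thompson's group $V$ is at most sextic.
arXiv:2608.03813.

\bibitem[Mig25]{Migliorini}
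Migliorini, M. (2025). Thompson's group $T$ has quadratic Dehn function.
\emph{Forum Math. Sigma}, 13:e109.

\bibitem[Mor68]{Morrison}
Morrison, D. R. (1968). PATRICIA---Practical algorithm to retrieve information coded in
alphanumeric. \emph{J. ACM}, 15:514--534.

\bibitem[Pap96]{Papasoglu}
Papasoglu, P. (1996). On the asymptotic cone of groups satisfying a quadratic isoperimetric
inequality. \emph{J. Differential Geom.}, 44:789--806.

\bibitem[Ste92]{Stein}
Stein, M. (1992). Groups of piecewise linear homeomorphisms.
\emph{Trans. Amer. Math. Soc.}, 332:477--514.

\bibitem[WZZ15]{WZZ}
Wang, K., Zheng, Z.-J., and Zhang, J. (2015). The Dehn function of Richard Thompson's group
$T$. arXiv:1511.04148.

\bibitem[Wei26]{Weis}
Weis, J. (2026). Polynomial filling functions of sublevel sets in CAT(0) cube complexes.
arXiv:2610.06276.

\bibitem[You13]{Young}
Young, R. (2013). The Dehn function of $\mathrm{SL}(n;\mathbb{Z})$. \emph{Ann. of Math.},
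177:969--1027.

\end{thebibliography}
\end{document}
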